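# An Extrapolated Newton Method with Superlinear Convergence for Degenerate Nonsmooth Nonconvex Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Superlinear convergence results in nonsmooth optimization usually require regularity at the solution, such as a nonsingular generalized Jacobian, strict complementarity, or an error bound. We show that no such condition is needed for subanalytic problems, a class that contains all semialgebraic ones. We construct a globally convergent method that combines a random quadratic regularization, finite-difference Newton steps, and extrapolation. Almost surely, its iterates converge to a stationary point and come within distance $\varepsilon$ of it after $O(\log\log(1/\varepsilon))$ oracle calls, with constants depending on the instance. We prove this for nonconvex composite problems with a proximal oracle, for convex and weakly convex functions given by a subgradient black box, and for coercive locally Lipschitz semialgebraic functions. The dependence on $\varepsilon$ is optimal.

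## 1 Introduction

We consider composite problems of the form

$$\min_{x\in\mathbb R^n}\ \psi(x):=f(x)+\varphi(x),\tag{1.1}$$

where $f$ is smooth and possibly nonconvex, and $\varphi$ is convex, proper, and lower semicontinuous. Yang, Milzarek, Wen, and Zhang [28] treat (1.1) by applying stochastic quasi-Newton steps to a proximal fixed-point equation, each followed by a proximal gradient step. They prove global convergence at the rate of a first order method. They also observe fast local convergence, and suggest that it can be explained by regularity of the equation at the solution.

Regularity conditions can rarely be checked in advance. They fail for $\psi(x)=x^4$, for many semidefinite programs, and for many overparametrized models. Still less is known when $\varphi$ is available only through values and subgradients. Superlinear convergence in that setting has been a goal of nonsmooth optimization since the 1970s [20]. We ask whether a single method can converge superlinearly on all such problems, however degenerate they are.

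### 1.1 Contribution

We give a positive answer for subanalytic problems in three oracle models.

- **(O.1)** The oracle evaluates $\nabla f$ and the proximity operator of $\varphi$.
- **(O.2)** The function $\varphi$ is finite. The oracle returns $\nabla f(x)$, $\varphi(x)$, and an arbitrary element of $\partial\varphi(x)$.
- **(O.3)** The function $\psi$ is merely locally Lipschitz. The oracle returns $\psi(x)$ and an arbitrary Clarke subgradient.

Let $x_T$ be the current iterate after $T$ oracle calls. In each model we show that, almost surely, there are a stationary point $x^*$ and $c>0$ with

$$\|x_T-x^*\|\le \exp(-e^{cT})\quad\text{for all large }T.\tag{1.2}$$

The individual results are as follows.

- Theorem 3.5 proves (1.2) for problem (1.1) in model (O.1). Solutions need not be isolated, and no growth, complementarity, or nonsingularity condition is imposed. It covers every semidefinite program that has a KKT point.
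- Theorem 4.3 proves (1.2) in model (O.2). Thus every finite convex subanalytic function that has a minimizer can be minimized superlinearly from a black box, with all oracle calls counted.
- Theorem 4.5 proves (1.2) in model (O.3) for coercive globally subanalytic functions. This includes the semialgebraic class for which Lewis and Overton [17] asked for linear convergence of BFGS.
- Proposition 5.1 shows that no randomized method improves on the doubly exponential form of (1.2).

The results are asymptotic. Both $c$ and the length of the initial phase depend on the instance, and that phase may be very long. We assume exact oracles and real arithmetic, so for a finite sum one gradient means one pass over the data. In (O.1) and (O.2) the method uses only linear algebra and convex quadratic programs. In (O.3) it uses exhaustive searches, and the result concerns oracle complexity alone. We make no claim about practical efficiency.

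### 1.2 Related Work

Semismooth Newton methods converge superlinearly when the generalized Jacobians at the solution are nonsingular [24]. This condition has been relaxed to error bounds combined with strict complementarity [15] and, for proximal Newton methods, to Hölder subregularity of order above $1/2$ [21].

For black boxes, Lemaréchal and Mifflin [16] obtained superlinear convergence in one dimension. The $\mathcal{VU}$-algorithm [19] is superlinear in its serious steps under structural assumptions. Other fast methods require a nondegenerate finite maximum [18], sharp growth and a known optimal value [7], or higher derivatives and a growth condition [14]. For generic semialgebraic functions, Davis and Jiang [11] obtained a nearly linear local rate. BFGS itself can converge to a nonstationary point of a convex function [27]. We know of no earlier method that is superlinear on any of our three classes without further assumptions.

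Several of our ingredients are classical. Random homotopies go back to Chow, Mallet-Paret, and Yorke [8], and generic regularity in semialgebraic optimization is studied in [13]. Extrapolation in a fractional power of the homotopy parameter is the endgame of Morgan, Sommese, and Wampler [22] for analytic systems, and is the closest precursor of our scheme. Basu and Mohammad-Nezhad [1] study the same reparametrization for the semidefinite central path.

We show that a random regularization path of a *nonsmooth* problem stays polynomially far from every kink of a suitable equation, which makes such an endgame converge quadratically. We then construct two ways of evaluating this equation from a black box at bounded cost.

### 1.3 Organization

Section 2 presents the method. Section 3 analyzes it and treats (O.1). Section 4 treats (O.2) and (O.3), and section 5 gives the lower bound. Two auxiliary proofs are in the appendix.

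### 1.4 Notation

Norms are Euclidean or spectral, and balls are closed. We write
$$P_\lambda(z):=\arg\min_y\ \varphi(y)+\tfrac1{2\lambda}\|y-z\|^2.$$
A point $x$ is stationary if $0\in\partial\psi(x)$. Here $\partial\psi=\nabla f+\partial\varphi$ for (1.1), and $\partial\psi$ is the Clarke subdifferential in (O.3). "Small" means positive and sufficiently small. The letter $C$ denotes constants that may change from line to line.

## 2 An Extrapolated Newton Method

### 2.1 Preliminaries and First Order Optimality

We call a set or map *definable* if it is globally subanalytic. Semialgebraic sets and bounded subanalytic sets are definable. We use the following standard facts [12].

**(F.1)** A set described by a first order formula in definable sets is definable. A definable family of nonempty sets has a definable selection.

**(F.2)** A definable subset of $\mathbb R^n$ is null if and only if its dimension is less than $n$; for $n=1$ it is then finite. Definable maps do not increase dimension, and the dimensions of base and fibers add. A definable map on an open set is $C^2$ outside a relatively closed definable null set.

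**(F.3)** A definable subset of $(0,1)\times\mathbb R^n$ with finite fibers over $\mu\in(0,1)$ is, for small $\mu$, a finite union of graphs of definable maps. A definable function of small $\mu$ is a convergent Laurent series in $\mu^{1/q}$ with finitely many negative powers, for some $q\in\mathbb N$.

These facts turn qualitative statements into polynomial bounds.

**Lemma 2.1.** *Let $S(\mu,\epsilon)$ be a definable statement that remains true when $\epsilon>0$ is decreased. Suppose that for each small $\mu$ it holds for some $\epsilon>0$. Then there is $p\in\mathbb N$ such that $S(\mu,\mu^p)$ holds for all small $\mu$.*

*Proof.* Half the supremum of the valid $\epsilon\le1$ is a positive definable function of $\mu$. Apply (F.3). ∎

For an anchor $a\in\mathbb R^n$ and $\mu\in[0,1)$, put $f_\mu:=f+\frac\mu2\|\cdot-a\|^2$ and $\psi_\mu:=f_\mu+\varphi$. Robinson's normal map [25] is

$$N_\mu(z):=\nabla f_\mu(P_\lambda(z))+\lambda^{-1}(z-P_\lambda(z))\ \in\ \partial\psi_\mu(P_\lambda(z)).\tag{2.1}$$

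Its zeros are the points $z=x-\lambda\nabla f_\mu(x)$ with $x$ stationary for $\psi_\mu$, and then $x=P_\lambda(z)$. We take $\lambda=1$ in (O.1), and $\lambda=\mu^\ell$ in (O.2) for an integer parameter $\ell$. Section 4.2 defines a different map $N_\mu$ for (O.3).

### 2.2 Algorithmic Framework

For a random anchor, the zeros of $N_\mu$ form finitely many paths that are analytic in $s=\mu^{1/q}$. Newton's method converges within distance $s^p$ of a path, for some fixed $p$. Extrapolation of high enough order therefore predicts the point at $s^2$ well enough for Newton's method to take over again. The integers involved are unknown, so the method guesses them and begins a new stage when a test fails.

Below, $\widetilde N_\mu$ is the computed value of $N_\mu$, which is exact except in (O.2). The starting procedure and the stationarity test depend on the model and are specified later.

> **Algorithm 1.** Given $x^0\in\operatorname{dom}\psi$, draw $a$ uniformly from the unit ball around $x^0$. Fix a sequence $(\ell_r,q_r)$ in which every pair of positive integers occurs infinitely often. For $r=1,2,\dots$, run the following stage.
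>
> **1. Start.** Set $\ell=\ell_r$, $q=q_r$, $m=r+1$, and $s_0=2^{-r-2}$. Find $z^0$ with $\|N_{s_0^q}(z^0)\|\le s_0^{2m}$. For $k=0,1,\dots$, perform steps 2–4 with $s=s_k$.
>
> **2. Correct.** For $j=0,\dots,3m$, set $t_j=s+js^m$, $\mu=t_j^q$, $z=z^k$, and $\delta=s^{m/2}$. While $\delta>s^{3m^2}$, form the matrix $J$ with columns $(\widetilde N_\mu(z+\delta e_i)-\widetilde N_\mu(z))/\delta$ and update
> $$z\leftarrow z-J^{-1}\widetilde N_\mu(z),\qquad \delta\leftarrow\delta^{3/2}.$$
> Call the result $z^{k,j}$.
>
> **3. Extrapolate.** Set $s_{k+1}=s^2$. Let $z^{k+1}$ be the value at $s_{k+1}$ of the polynomial of degree at most $3m$ through the points $(t_j,z^{k,j})$.
>
> **4. Test.** End the stage if some $J$ was singular, if $\|z^{k+1}-z^k\|>\sqrt s$, or if $z^k$ fails the stationarity test.

The reported iterate is $P_1(z^k)$ in (O.1) and $z^k$ otherwise. Since $s\le1/8$ and $m\ge2$, all nodes $t_j$ lie in $[s,2s]$. The loop in step 2 runs $\lceil\log_{3/2}(6m)\rceil$ times. One iteration therefore evaluates $\widetilde N$ at $O(nm\log m)$ points, independently of $k$.

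## 3 Global and Superlinear Convergence Analysis

### 3.1 Assumptions and First Properties

**Assumption 1.** In (O.1) and (O.2) we assume:

- (A.1) $\nabla f$ is Lipschitz continuous with a known constant $L$.
- (A.2) $\psi$ has bounded sublevel sets, or $\psi$ is convex and has a minimizer.
- (A.3) The graphs of $f$ and $\varphi$ are subanalytic.

Condition (A.3) covers analytic losses, such as the logistic loss, together with semialgebraic regularizers and constraints.

We call a family $(N_\mu)$ *admissible* if $N_\mu=\mu(A(\cdot,\mu)-a)$, where $A:\mathbb R^n\times(0,1)\to\mathbb R^n$ is continuous, does not depend on $a$, and is definable on $K\times(0,1)$ for every ball $K$. The next lemma is proved in the appendix.

**Lemma 3.1.** *Under Assumption 1, the family (2.1) is admissible for every $\ell$. Step 1 can be carried out with finitely many oracle calls by a proximal gradient method. Moreover, there is a ball $K$, independent of the stage, that contains $z^0$ whenever $2m\ge q$.*

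We now describe the regularization paths.

**Lemma 3.2.** *Let $(N_\mu)$ be admissible. Let $E\subset\mathbb R^n$ be a null set, independent of $a$, whose intersection with every ball is definable. For almost every $a$ and every ball $K$ there are integers $p,q\ge2$ and finitely many maps $\zeta_i$, analytic near $0\in\mathbb R$, such that for all small $\mu$:*

1. *The set $Z_\mu:=\{z\in K:N_\mu(z)=0\}$ consists of the points $\zeta_i(\mu^{1/q})$ and does not meet $E$.*
2. *For $\bar z\in Z_\mu$, the map $N_\mu$ is $C^2$ on the ball of radius $\mu^p$ around $\bar z$. Its first two derivatives on that ball, and $N_\mu'(\bar z)^{-1}$, have norm at most $\mu^{-p}$.*
3. *$\|N_\mu(z)\|\ge\mu^p\min\{1,\operatorname{dist}(z,Z_\mu)\}$ for all $z\in K$.*

*Proof.* Call $z$ *bad for* $\mu$ if $z\in E$, if $A(\cdot,\mu)$ is not $C^2$ near $z$, or if its Jacobian at $z$ is singular. For fixed $\mu$, the image of the bad points under $A(\cdot,\mu)$ is null, by (F.2) and Sard's theorem. By Fubini's theorem, for almost every $a$ the set of $\mu$ for which $N_\mu$ has a bad zero is null.

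Fix such an $a$ and a ball $K$. The set of $\mu$ with a bad zero in $K$ is null and definable, hence finite. So for small $\mu$, all points of the compact set $Z_\mu$ are nonsingular zeros, and $Z_\mu$ is finite. Now (F.3) gives the first claim. The series contain no negative powers because $K$ is bounded.

For each fixed small $\mu$, the second claim holds with some $\epsilon>0$ in place of $\mu^p$. So does the third: near a nonsingular zero $\|N_\mu\|$ grows at least linearly, and on the rest of $K$ it is bounded away from zero. Lemma 2.1 completes the proof. ∎

### 3.2 Convergence Analysis of Algorithm 1

**Proposition 3.3.** *In the situation of Lemma 3.2, suppose that for all $m$ above some threshold and all $s$ below some threshold,*

$$\|\widetilde N_\mu(z)-N_\mu(z)\|\le s^{6m^2}\quad\text{if } s^q\le\mu\le(2s)^q\text{ and }\operatorname{dist}(z,Z_\mu)\le2s^{m/2}.\tag{3.1}$$

*Then there are $\bar m$, $\bar s$, and $C$ with the following property. If $m\ge\bar m$, $s_0\le\bar s$, and step 1 returns $z^0\in K$, then steps 2 and 3 are well defined for all $k$, and one of the paths $\zeta=\zeta_i$ satisfies*

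$$\|z^k-\zeta(s_k)\|\le s_k^m,\qquad \|z^k-\zeta(0)\|\le Cs_k,\qquad \|z^{k+1}-z^k\|\le\sqrt{s_k}.\tag{3.2}$$

*Proof.* Replace $p$ by $pq$. Then for $s^q\le\mu\le(2s)^q$, the bounds of Lemma 3.2 hold with $s^{\pm p}$ in place of $\mu^{\pm p}$. Let $m\ge8p+2$. All constants and smallness conditions on $s$ below are independent of $m$.

The last two inequalities in (3.2) follow from the first, which we prove by induction. For $k=0$, part 3 of Lemma 3.2 gives $\operatorname{dist}(z^0,Z_{s_0^q})\le s_0^{2m-p}\le s_0^m$. This selects the path $\zeta$. Now assume the claim for $k$, and write $s=s_k$.

*Correction.* Fix $j$ and let $\bar z=\zeta(t_j)$. Since $ms^{m/2}\le2s$, for small $s$ we have
$$\|z^k-\bar z\|\le(1+3Cm)s^m\le s^{m/2}.$$
Suppose that $\|z-\bar z\|\le\delta$ at the beginning of a pass through the loop. Then $\delta\le s^{4p+1}$, and by (3.1) all evaluation errors are at most $\delta^2$. Each column of $J-N_\mu'(\bar z)$ has norm at most $2\delta s^{-p}+2\delta$. For $s\le1/(144n)$ this gives
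$$\|J-N_\mu'(\bar z)\|\le4\sqrt n\,\delta s^{-p},\qquad\|J^{-1}\|\le2s^{-p}.$$
By Taylor's formula, $\|J(z-\bar z)-\widetilde N_\mu(z)\|\le6\sqrt n\,s^{-p}\delta^2$. The new error is therefore at most
$$12\sqrt n\,s^{-2p}\delta^2\le12\sqrt{ns}\,\delta^{3/2}\le\delta^{3/2}.$$
Hence $\|z^{k,j}-\zeta(t_j)\|\le s^{3m^2}$ for every $j$.

*Extrapolation.* The nodes have spacing $s^m$ and lie within $2s$ of $s^2$. The absolute values of the Lagrange weights thus sum to at most
$$\frac{(2s)^{3m}}{s^{3m^2}}\sum_{j=0}^{3m}\frac1{j!\,(3m-j)!}\le\frac{2(2s)^{3m}}{s^{3m^2}}.$$
So the errors in the $z^{k,j}$ contribute at most $2(2s)^{3m}$ to the error in $z^{k+1}$. Since $\zeta$ is analytic, $\|\zeta^{(i)}\|\le C^{i+1}i!$ near $0$ for all $i$. The interpolation remainder is therefore at most $C(2Cs)^{3m+1}$. Altogether, for small $s$,
$$\|z^{k+1}-\zeta(s^2)\|\le(Cs)^{3m}\le s^{2m}=s_{k+1}^m.\qquad∎$$

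The next lemma isolates what remains to be checked in each model.

**Lemma 3.4.** *Suppose that step 1 always terminates and that, within each stage, an iteration uses a bounded number of oracle calls. Suppose further that*

- *(a) in any stage that never ends, the limit of the iterates is stationary;*
- *(b) some stage, if it is reached, never ends.*

*Then (1.2) holds.*

*Proof.* By (b), after finitely many oracle calls the method enters a stage that never ends. In that stage $\|z^{k+1}-z^k\|\le\sqrt{s_k}$ and $s_k=s_0^{2^k}$. Hence $z^k$ converges to a point $z^*$, and $\|z^k-z^*\|\le2\sqrt{s_k}$. The reported iterates obey the same bound because $P_1$ is nonexpansive. Since $k$ grows at least linearly in $T$, (a) gives (1.2). ∎

In (O.1), the stationarity test is $\|N_0(z^k)\|\le\sqrt{s_k}$.

**Theorem 3.5.** *Under Assumption 1, Algorithm 1 in model (O.1) satisfies (1.2) almost surely.*

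*Proof.* The map $N_0$ is Lipschitz continuous. If a stage never ends, then $N_0(z^*)=0$, so $P_1(z^*)$ is stationary. This proves (a).

Apply Lemma 3.2 with $E=\emptyset$ and the ball from Lemma 3.1. The resulting $q$ is used in stages with arbitrarily large $m$ and arbitrarily small $s_0$, and Proposition 3.3 applies to them. Letting $s\to0$ in $N_{s^q}(\zeta(s))=0$ gives $N_0(\zeta(0))=0$. Hence $\|N_0(z^k)\|\le Cs_k\le\sqrt{s_k}$ if $s_0$ is small. All tests are passed, which proves (b). ∎

**Corollary 3.6.** *Suppose that the semidefinite program $\min\{\langle B,X\rangle:\mathcal AX=b,\ X\succeq0\}$ has a KKT point. Almost surely, Algorithm 1 comes within distance $\varepsilon$ of a KKT point using $O(\log\log(1/\varepsilon))$ eigenvalue decompositions and linear solves.*

*Proof.* Apply Theorem 3.5 with $\varphi$ the indicator function of $\{X\succeq0,\ S\succeq0\}$ and
$$f(X,y,S)=\|\mathcal AX-b\|^2+\|\mathcal A^*y+S-B\|^2+(\langle B,X\rangle-b^\top y)^2.\qquad∎$$

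## 4 Black-Box Oracles

### 4.1 Convex and Weakly Convex Functions

In (O.2) we must evaluate $P_\lambda$ to the accuracy (3.1) with a number of oracle calls that stays bounded as $s\to0$. The cost of general cutting-plane methods grows like $\log(1/s)$, which would destroy the rate. We use the following step instead. Its choice of directions is borrowed from the volume algorithm of Betke and Henk [2].

> **Bundle step.** The input is $z$, $\lambda$, a guess $x$ for $P_\lambda(z)$, and an error estimate $\delta$. Put $\rho=\delta/\sqrt\lambda$ and $\sigma=\lambda^{1/4}$.
>
> For $i=1,\dots,n$, choose a unit vector $w_i$ orthogonal to $d_j+\sigma w_j$ for all $j<i$. Query the points $x\pm\rho w_i$. Let $g_i^\pm$ be the subgradients and $l_i^\pm$ the linearizations of $\varphi$ obtained there, and set $d_i=g_i^+-g_i^-$.
>
> Return the minimizer $x^+$ of the quadratic function
> $$y\mapsto\langle g_1^+,y\rangle+\frac{\|y-z\|^2}{2\lambda}+\frac1{2\lambda\rho}\sum_{i=1}^n\big(l_i^+(y)-l_i^-(y)\big)^2.$$

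Let $\Pi_u$ be the orthogonal projector onto the span of $\partial\varphi(u)-\partial\varphi(u)$. We call $\bar z$ *typical* if there is $\kappa\ge1$ such that for every $\eta>0$ there is $\epsilon>0$ with the following property. Whenever $v\in\partial\varphi(u)$, $\|u+v-\bar z\|\le\epsilon$, $g\in\partial\varphi(y)$, and $\|y-u\|\le\epsilon$, we have

$$\|g\|\le\kappa,\qquad\max_{g',g''\in\partial\varphi(u)}\langle g'-g'',w\rangle\ge\|\Pi_uw\|/\kappa\quad\text{for all }w,\tag{4.1}$$
$$\|(I-\Pi_u)(g-v)\|\le\kappa\|y-u\|,\tag{4.2}$$
$$\varphi(u)-\varphi(y)-\langle g,u-y\rangle\le\eta\|y-u\|.\tag{4.3}$$

**Lemma 4.1.** *The set $E$ of points that are not typical is null, and its intersection with every ball is definable.*

The proof is in the appendix. Near a typical point, the bundle step is a strong contraction.

**Lemma 4.2.** *Let $\bar v\in\partial\varphi(\bar x)$, and let $\bar x+\bar v$ be typical. There is $C$ such that for every small $\lambda$ there is $\epsilon>0$ with the following property. If $\|z-(\bar x+\lambda\bar v)\|\le\epsilon$ and $\|x-P_\lambda(z)\|\le\delta\le\epsilon$, then every possible output satisfies*
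$$\|x^+-P_\lambda(z)\|\le C\sqrt\lambda\,\delta.$$

*Proof.* Put $u=P_\lambda(z)$, $v=(z-u)/\lambda\in\partial\varphi(u)$, and $\Pi=\Pi_u$. All query points lie within $2\rho$ of $u$. For fixed $\lambda$ we have $u+v\to\bar x+\bar v$ as $\epsilon\to0$. We can therefore choose $\epsilon$ so that $\rho\le\sigma$ and (4.1)–(4.3) hold with $\eta=\lambda$ for all $\|y-u\|\le2\rho$. Constants below depend only on $n$ and $\kappa$.

Let $g',g''\in\partial\varphi(u)$. Monotonicity gives $\langle g_i^+-g',x-u+\rho w_i\rangle\ge0$, so $\langle g_i^+-g',w_i\rangle\ge-2\kappa\sqrt\lambda$. In the same way, $\langle g''-g_i^-,w_i\rangle\ge-2\kappa\sqrt\lambda$. Put $\pi_i=\|\Pi w_i\|+\sigma$. For small $\lambda$, (4.1) yields
$$\langle d_i+\sigma w_i,w_i\rangle\ge\|\Pi w_i\|/\kappa-4\kappa\sqrt\lambda+\sigma\ge\pi_i/(2\kappa).$$
By (4.2), $\|(I-\Pi)d_j\|\le4\kappa\rho$. Hence for all $i,j$,
$$|\langle d_j+\sigma w_j,w_i\rangle|\le2\kappa\|\Pi w_i\|+4\kappa\rho+\sigma\le5\kappa\pi_i.$$
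The matrix $S$ with entries $S_{ij}=\langle d_j+\sigma w_j,w_i\rangle/\pi_i$ is upper triangular. The last two estimates show that $\|S^{-1}\|\le C$.

Let $D$ and $W$ have columns $d_i$ and $w_i$. Then $D+\sigma W$ is invertible, since $S$ is. For $b$ in the range of $\Pi$, solve $(D+\sigma W)\alpha=b$. The entries of $S\alpha$ are $\langle b,w_i\rangle/\pi_i$ and have size at most $\|b\|$. Thus $\|\alpha\|\le C\|b\|$, and for small $\lambda$,
$$\|\Pi D\alpha-b\|\le C\sigma\|b\|\le\|b\|/2.$$
It follows that $\Pi D$ maps onto the range of $\Pi$ and has a right inverse of norm at most $C$. Since $\|(I-\Pi)D\|\le C\rho$, every singular value $\varsigma$ of $D$ satisfies $\varsigma\ge1/C$ or $\varsigma\le C\rho$. Using the right inverse and (4.2), we can also write
$$v-g_1^+=D\alpha+\beta,\qquad\|\alpha\|\le C,\quad\|\beta\|\le C\rho.$$

Set $\theta_i=(l_i^+(u)-l_i^-(u))/(\lambda\rho)$. Convexity and (4.3) give $|\theta_i|\le2$. The optimality condition for $x^+$ reads
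$$H(x^+-u)=D(\alpha-\theta)+\beta,\qquad H:=\lambda^{-1}I+(\lambda\rho)^{-1}DD^\top.$$
We have $\|H^{-1}\|\le\lambda$. The singular values of $H^{-1}D$ are $\lambda\rho\varsigma/(\rho+\varsigma^2)$, which is at most $C\lambda\rho$ in both cases. Therefore $\|x^+-u\|\le C\lambda\rho=C\sqrt\lambda\,\delta$. ∎

We can now specify Algorithm 1 in (O.2).

*Evaluation.* To compute $\widetilde N_\mu(z)$, start from $x=z$ and apply $x\leftarrow z-\lambda\nabla f_\mu(x)$ a total of $m$ times. Then perform $7m^2$ bundle steps, with $\delta=s^{m/2-1+i}$ in step $i=0,1,\dots$. Insert the result into (2.1) in place of $P_\lambda(z)$. This takes $O(nm^2)$ oracle calls.

*Test.* The test uses one extra proximal step on a cutting-plane model. Let $\varphi_k$ be the maximum of the linearizations of $\varphi$ at $z^0,y^0,\dots,y^{k-1}$, and set
$$Q_k(y)=\langle\nabla f(z^k),y-z^k\rangle+\tfrac12\|y-z^k\|^2,\qquad y^k=\arg\min_y\ \varphi_k(y)+Q_k(y).$$
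The test is passed if
$$\varphi(z^k)\le\varphi(y^k)+Q_k(y^k)+\sqrt{s_k}.\tag{4.4}$$

**Theorem 4.3.** *Under Assumption 1, Algorithm 1 in model (O.2) satisfies (1.2) almost surely, whichever subgradients the oracle returns.*

Taking $f=0$ covers convex functions. If $\psi+\frac L2\|\cdot\|^2$ is convex, taking $f=-\frac L2\|\cdot\|^2$ covers the weakly convex function $\psi$.

*Proof.* We verify the two conditions of Lemma 3.4.

(a) Suppose that a stage never ends, so that $z^k\to x^*$. Since $\varphi_0\le\varphi_k\le\varphi$, the sequence $(y^k)$ is bounded. For $j<k$ we have $\varphi(y^k)-\varphi_k(y^k)\le C\|y^k-y^j\|$. A bounded sequence has no infinite uniformly separated subsequence, so
$$\varphi(y^k)-\varphi_k(y^k)\to0.\tag{4.5}$$
For every $y$, (4.4) and (4.5) give
$$\varphi(y)+Q_k(y)\ge\varphi_k(y^k)+Q_k(y^k)\ge\varphi(z^k)-o(1).$$
In the limit, $x^*$ minimizes $\varphi+\langle\nabla f(x^*),\cdot-x^*\rangle+\frac12\|\cdot-x^*\|^2$. Hence it is stationary.

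(b) Let $K$ be the ball from Lemma 3.1. Choose a ball $K_1$ containing $P_\lambda(K)$ for all $\lambda\le1$. Apply Lemma 3.2 to the family with $\lambda=1$, the set $E$ from Lemma 4.1, and a sufficiently large ball. It shows that for small $\mu$, the function $\psi_\mu$ has finitely many stationary points $\bar x$ in $K_1$, and that each $\bar x-\nabla f_\mu(\bar x)$ is typical.

Consider the following statement about $(\mu,\lambda,\epsilon)$, where $\epsilon\le\lambda\le1$:

> (∗) For each of these points $\bar x$, if $\|z-\bar x+\lambda\nabla f_\mu(\bar x)\|\le\epsilon$ and $\|x-P_\lambda(z)\|\le\delta\le\epsilon$, then every possible output of the bundle step is within $\mu\delta$ of $P_\lambda(z)$.

This statement is definable, because the step consists of $2n$ queries in a bounded set and semialgebraic operations. By Lemma 4.2, for each small $\mu$ there is $\lambda_0>0$ such that every $\lambda\le\lambda_0$ admits an $\epsilon>0$ satisfying (∗). By Lemma 2.1 we may take $\lambda_0=\mu^\ell$ for a fixed $\ell\ge2$. A second use of Lemma 2.1 shows that (∗) holds with $\lambda=\mu^\ell$ and $\epsilon=\mu^{p'}$, for some $p'$ and all small $\mu$.

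Fix this $\ell$, and apply Lemma 3.2 to the corresponding family and the ball $K$ to obtain $q\ge2$. Almost every anchor is valid for all $\ell$ simultaneously.

We check (3.1) for large $m$ and small $s$. Let $\bar z\in Z_\mu$, $\bar x=P_\lambda(\bar z)$, and $\|z-\bar z\|\le2s^{m/2}$. We have $\mu\le s$, $\lambda(L+1)\le s$, and $\|z-\bar x\|\le1$. Since $\bar x=\bar z-\lambda\nabla f_\mu(\bar x)$, the $m$ preliminary steps produce a point with
$$\|x-\bar x\|\le2\|z-\bar z\|+s^m.$$
Also $\|P_\lambda(z)-\bar x\|\le\|z-\bar z\|$. Hence
$$\|x-P_\lambda(z)\|\le7s^{m/2}\le s^{m/2-1}\le\mu^{p'}.$$
By (∗), each bundle step reduces the error bound by the factor $s$, so the final error is at most $s^{7m^2}$. The error in $N_\mu(z)$ is then at most $(L+1+s^{-q\ell})s^{7m^2}\le s^{6m^2}$.

Proposition 3.3 now applies to all late stages that use $(\ell,q)$. The points $P_\lambda(\zeta(s))$ are stationary for $\psi_{s^q}$ and converge to $x^*:=\zeta(0)$, so $x^*$ is stationary for $\psi$. The subgradient inequality at $x^*$ gives, for all $y$,
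$$\varphi(y)+Q_k(y)\ge\varphi(x^*)-\langle\nabla f(x^*),z^k-x^*\rangle-\tfrac{L^2}2\|z^k-x^*\|^2\ge\varphi(z^k)-Cs_k.$$
Thus (4.4) holds for all $k$ if $s_0$ is small, and the stage never ends. ∎

### 4.2 Locally Lipschitz Functions

Now let $\psi:\mathbb R^n\to\mathbb R$ be locally Lipschitz, definable, and coercive. Without convexity there is no normal map. We replace it by a continuous approximate subgradient, built by sampling as in [6] and discarding outliers as in Byzantine vector consensus [26].

Let $M=n(n+1)+1$. Draw $u_1,\dots,u_M$ once, uniformly from the unit ball and independently of each other and of $a$. Let $g_i$ be the forward-difference gradient of $\psi$ at $z+\mu u_i$ with step $\mu^\ell$. Define
$$G_\mu(z):=\arg\min_g\ \mu\|g\|^2+\sum_{|I|=M-n}\operatorname{dist}^2\big(g,\operatorname{conv}\{g_i:i\in I\}\big),$$
where $I$ ranges over subsets of $\{1,\dots,M\}$, and put
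$$N_\mu(z):=G_\mu(z)+\mu(z-a).$$
The minimizer is unique and depends continuously and definably on $(z,\mu)$. So this family is admissible.

**Lemma 4.4.** *Almost surely, for every ball $K$ there are $\ell$ and $C$ such that for all small $\mu$, all $z\in K$, and all $v_i\in\partial\psi(z+\mu u_i)$,*
$$\operatorname{dist}\big(G_\mu(z),\operatorname{conv}\{v_1,\dots,v_M\}\big)\le C\sqrt\mu.\tag{4.6}$$

*Proof.* Let $\Sigma$ be a closed definable null set outside which $\psi$ is $C^2$. The set of tuples $(z,\mu,u_1,\dots,u_{n+1})$ with $\mu>0$ and all $z+\mu u_i\in\Sigma$ has dimension at most
$$(n+1)+(n+1)(n-1)=n(n+1).$$
Its fiber over almost every $(u_1,\dots,u_{n+1})$ is therefore finite. The same holds for any other $n+1$ indices. Hence, almost surely, for small $\mu$ no point $z$ has more than $n$ sample points in $\Sigma$.

By compactness and Lemma 2.1, there is $p$ with the following property for small $\mu$. Each $z\in K$ has at least $M-n$ sample points around which $\psi$ is $C^2$ on a ball of radius $\mu^p$, with Hessian bounded by $\mu^{-p}$. Take $\ell=p+1$. At these points, $\|g_i-v_i\|\le\sqrt n\,\mu$.

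Any $n+1$ of the sets $I$ omit at most $n(n+1)<M$ indices in total, so they share an index. By Helly's theorem, all the convex hulls in the definition of $G_\mu$ have a common point. Its norm is at most $\max_i\|g_i\|\le C$. Comparing objective values shows that $G_\mu(z)$ is within $C\sqrt\mu$ of every hull. Choosing $I$ among the accurate indices gives (4.6). ∎

In step 1, take a point of least norm among all $z\in s_0^{3m}\mathbb Z^n$ with $\|z\|\le1/s_0$ and $\|N_{s_0^q}(z)\|\le s_0^{2m}$. If there is none, end the stage. In step 4, query subgradients $v_i$ at the points $z^k+s_k^qu_i$, and test whether
$$\operatorname{dist}(0,\operatorname{conv}\{v_1,\dots,v_M\})\le\sqrt{s_k}.$$

**Theorem 4.5.** *Let $\psi$ be locally Lipschitz, definable, and coercive. Then Algorithm 1 in model (O.3) satisfies (1.2) almost surely.*

*Proof.* Condition (a) of Lemma 3.4 holds because $\partial\psi$ is upper semicontinuous with compact convex values.

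For (b), we first claim that there is $R>0$ such that
$$-\nu x\notin\partial\psi(x)\quad\text{whenever }\|x\|=R\text{ and }\nu\ge0.\tag{4.7}$$
Otherwise (F.1) gives definable selections $x(R)$ and $\nu(R)$ violating (4.7), and $x(\cdot)$ is $C^1$ for large $R$. Definable locally Lipschitz functions obey the chain rule $(\psi\circ x)'=\langle v,x'\rangle$ for all $v\in\partial\psi(x)$, almost everywhere along such a curve [10, Theorem 5.8]. This gives $(\psi\circ x)'(R)=-\nu(R)R\le0$ almost everywhere, which contradicts coercivity.

Choose $\ell$ by Lemma 4.4 for the ball of radius $R+2$. By (4.6), (4.7), and upper semicontinuity, for small $\mu$ we have $N_\mu(z)\ne-\nu z$ whenever $\|z\|=R$ and $\nu\ge0$. Apply Brouwer's theorem to the projection of $z-N_\mu(z)$ onto the ball of radius $R$. It follows that $N_\mu$ has a zero in that ball.

Apply Lemma 3.2 to the ball $K$ of radius $R+1$, and consider a late stage that uses $(\ell,q)$. A grid point nearest to this zero lies in $K$ and has residual at most $\sqrt n\,s_0^{3m-pq}\le s_0^{2m}$. So step 1 returns $z^0\in K$, and Proposition 3.3 applies. It gives $\|N_{s_k^q}(z^k)\|\le s_k^{m-pq}\le s_k$. Since $q\ge2$, (4.6) yields
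$$\operatorname{dist}(0,\operatorname{conv}\{v_1,\dots,v_M\})\le Cs_k\le\sqrt{s_k}.$$
The stage never ends. ∎

## 5 Optimality of the Rate

The following is a randomized version of a classical bound of Brent, Winograd, and Wolfe [5]. It applies to all three models.

**Proposition 5.1.** *For every randomized method that queries values and derivatives, there is a strongly convex definable $f:\mathbb R\to\mathbb R$ with Lipschitz derivative and minimizer $x^*$ such that, almost surely, the query points satisfy $|x_T-x^*|\ge\exp(-C3^T)$ for some $C$ and all $T$.*

*Proof.* On $I=[-\frac12,\frac12]$ let $f(x)=x^2/2+\sum_{j\ge0}\gamma_jx^j$, with independent standard normal $\gamma_j$. Extend $f$ to a $C^1$ function with $f''=1$ outside $I$. We may assume that all queries lie in $I$. With positive probability, $\frac12\le f''\le2$ on $I$ and $|f'(0)|<\frac14$. On this event $f$ has the required properties and $x^*\in I$.

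Condition on the method's random choices and on its first $T$ answers. Then $f'(x_{T+1})$ is Gaussian. The polynomial $w(x)=(x-x_{T+1})\prod_{i\le T}(x-x_i)^2$ can be added to $f$ without changing those answers, and its coefficient vector has norm at most $2^{2T+1}$. The conditional standard deviation of $f'(x_{T+1})$ is therefore at least $2^{-2T-1}|w'(x_{T+1})|$. By the Borel–Cantelli lemma, almost surely, for all large $T$,
$$|f'(x_{T+1})|\ge8^{-T}\prod_{i\le T}(x_{T+1}-x_i)^2.$$
Moreover, almost surely no query is a zero of $f'$.

On the event above, let $e_T=\min_{i\le T}|x_i-x^*|\in(0,1]$. If $e_{T+1}<e_T/2$, then $|x_{T+1}-x_i|\ge e_i/2$ for all $i\le T$, and so $2e_{T+1}\ge32^{-T}\prod_{i\le T}e_i^2$. This bound also holds if $e_{T+1}\ge e_T/2$. The sums $S_T=\sum_{i\le T}\log(1/e_i)$ thus satisfy $S_{T+1}\le3S_T+CT$, so $S_T=O(3^T)$. Fubini's theorem gives a single function $f$ for which this holds almost surely. ∎

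## 6 Conclusion

On subanalytic problems, degeneracy, nonconvexity, and black-box access do not prevent superlinear convergence. Each instance can be solved to accuracy $\varepsilon$ with $O(\log\log(1/\varepsilon))$ oracle calls, and this order cannot be improved. Two questions remain open. The first is whether the constants can be bounded in terms of natural data, such as the singularity degree of a semidefinite program. The second is whether the exhaustive searches in section 4.2 can be avoided.

## 7 Appendix: Proofs of Auxiliary Results

### 7.1 Proof of Lemma 3.1

*Admissibility.* Let $z$ range over a ball. In both models, $x=P_\lambda(z)$ and $g=(z-x)/\lambda\in\partial\varphi(x)$ stay bounded, and hence so does $\varphi(x)$. The function $\varphi$ is continuous along segments in its domain. By convexity, it therefore suffices to test the subgradient inequality at points $y$ with $(y,\varphi(y))$ in a sufficiently large ball. By (A.3) and (F.1), $P_\lambda(z)$ is definable in $(z,\mu)$. The gradient $\nabla f$ is also definable on balls, and all these maps are continuous. Formula (2.1) then has the required form.

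*Starting procedure.* Let $L'=L+1$ and
$$h_x(y)=\varphi(y)+\langle\nabla f_\mu(x),y-x\rangle+\tfrac{L'}2\|y-x\|^2.$$
Then $\psi_\mu(y)-\psi_\mu(x)\le h_x(y)-h_x(x)$. Put $F^\lambda(x)=x-P_\lambda(x-\lambda\nabla f_\mu(x))$. Fix $\eta>0$ and start from $x=x^0$.

In (O.1), replace $x$ by the minimizer of $h_x$ until $\|F^{1/L'}(x)\|\le2\sqrt{\eta/L'}$.

In (O.2), compute $y$ with $h_x(y)\le\min h_x+\eta$. To do so, minimize $h_x$ with $\varphi$ replaced by a cutting-plane model, and add cuts until the model error at the minimizer is at most $\eta$. This terminates by the argument for (4.5). Move to $y$ if $h_x(y)\le h_x(x)-\eta$, and stop otherwise. On stopping, strong convexity of $h_x$ gives the same bound on $F^{1/L'}(x)$.

In both cases each move decreases $\psi_\mu$ by at least $\eta$, so the procedure ends by (A.2). The function $\lambda\mapsto\|F^\lambda(x)\|$ is nondecreasing and $\lambda\mapsto\|F^\lambda(x)\|/\lambda$ is nonincreasing [23, Lemma 2]. Hence $z^0:=x-\lambda\nabla f_\mu(x)$ satisfies
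$$\|N_\mu(z^0)\|\le(L'+\lambda^{-1})\|F^\lambda(x)\|\le2(L'+\lambda^{-1})\sqrt{\eta L'}.$$
Choose $\eta$ so that the right side is at most $s_0^{2m}$.

*Boundedness.* We have $\psi(x)\le\psi(x^0)+\frac12$. If the sublevel sets are bounded, this bounds $x$ and $z^0$. Suppose instead that $\psi$ is convex with a minimizer $\bar x$. The minimizer $x_\mu$ of $\psi_\mu$ satisfies $\|x_\mu-a\|\le\|\bar x-a\|$. For $u=P_\lambda(z^0)$, strong convexity and (2.1) give $\|u-x_\mu\|\le s_0^{2m-q}\le1$. Hence $z^0=u+\lambda(N_\mu(z^0)-\nabla f_\mu(u))$ is bounded. ∎

### 7.2 Proof of Lemma 4.1

The statement is local. We may therefore replace $\varphi$ by a definable Lipschitz convex function that agrees with it on a large ball. Definability of $E$ then follows from (F.1).

We use the projection formula of [4] in the strengthened form of [3, Theorem 1]; see also [9]. It provides a finite partition of $\mathbb R^n$ into definable $C^2$ manifolds $X$ such that each $u\in X$ has a constant $\kappa$ with
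$$\|\operatorname{proj}_{T_uX}(g-v)\|\le\kappa\|y-u\|\tag{7.1}$$
for all $y$ near $u$, all $g\in\partial\varphi(y)$, and all $v\in\partial\varphi(u)$.

Taking $y=u$ shows that the range of $\Pi_u$ lies in the normal space of $X$ at $u$. The pairs $(u,v)$ with $u\in X$, $v\in\partial\varphi(u)$, and $\dim\partial\varphi(u)<n-\dim X$ form a set of dimension less than $n$. So for all $z$ outside a definable null set, the point $u=P_1(z)$ satisfies $I-\Pi_u=\operatorname{proj}_{T_uX}$.

For such $z$, put $v=z-u$. Then (4.1) and (4.2) hold for some $\kappa\ge1$ and all $\|y-u\|\le1/\kappa$. Indeed, (4.2) is (7.1), and (4.1) holds because $\partial\varphi(u)$ has nonempty relative interior. The infimum of these $\kappa$ is a definable function of $z$. By (F.2), it is bounded near almost every point.

For any $g'\in\partial\varphi(u)$, the left side of (4.3) is at most $\langle g-g',y-u\rangle$. By upper semicontinuity of $\partial\varphi$, (4.3) therefore holds with $\eta=1/j$ on a neighborhood of $u=P_1(z)$, for every $z$ and $j\in\mathbb N$. The supremum of the valid radii at most $1$ is a positive definable function of $z$. By (F.2), it is bounded away from zero near almost every point. Removing these countably many null sets leaves only typical points. ∎
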